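\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\avg}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\wn}[1]{\lvert\!\lvert\!\lvert #1\rvert\!\rvert\!\rvert}
\DeclareMathOperator{\dv}{div}

\title{Polynomial Bounds on the Homogenization Length of\\ Nonlinear Elliptic Equations in High Contrast}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We ask how the length scale at which a nonlinear random medium homogenizes depends on its contrast $\Lambda$. For scalar monotone operators on $\R^d$ with $p$-growth and a unit range of dependence, we prove that when $p\neq d$ the homogenization error at scale $R$ is at most $C\Lambda^{C}R^{-\alpha}$ with overwhelming probability, where neither $C$ nor $\alpha>0$ depends on $\Lambda$. We obtain the same bound in the conformal case $p=d$ when the contrast is carried by a matrix weight. In particular, the homogenization length of the weighted $p$-Laplacian is polynomial in the contrast for every $p\in(1,\infty)$ and every $d\ge2$. Such a bound was conjectured for linear equations by Armstrong and Kuusi, and was recently proved in that case by Armstrong, Kuusi and Loher.
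\end{abstract}

\section{Introduction}
\label{sec:intro}

A conductor whose properties vary randomly at unit scale looks homogeneous from far away. For linear equations of fixed contrast, the rate at which this happens is known in great detail \cite{Yur86,GO11,AKM19}. The dependence on the contrast $\Lambda$ has been understood only recently. Armstrong and Kuusi \cite{AK25} bounded the homogenization length by $\exp(C\log^2\Lambda)$. They conjectured a bound by a fixed power of $\Lambda$, which they called ``perhaps the most important open problem in quantitative homogenization''. Armstrong, Kuusi and Loher \cite{AKL26} have now proved their conjecture.

Here we take up the same question for nonlinear equations, the model case being the weighted $p$-Laplace equation $\dv(c(x)|\nabla u|^{p-2}\nabla u)=0$. This equation describes power-law composites, and high contrast is the regime in which such a composite can be close to a percolation threshold. The homogenization length then plays the part of a correlation length. The question is whether it obeys a power law bound, as in the linear case, or whether nonlinearity can make it much larger.

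The precise setting is as follows. Fix $d\ge2$, $p\in(1,\infty)$ and $\Lambda\ge2$, and put $\gamma:=\max\{p,2\}$ and $\kappa:=\min\{1,p-1\}$. The \emph{medium} is a jointly measurable random map $a:\R^d\times\R^d\to\R^d$ with $a(x,0)=0$ and
\begin{equation}
\label{eq:class}
\begin{aligned}
(a(x,\xi)-a(x,\xi'))\cdot(\xi-\xi')&\ge\Lambda^{-1}(1+|\xi|+|\xi'|)^{p-\gamma}|\xi-\xi'|^{\gamma},\\
|a(x,\xi)-a(x,\xi')|&\le\Lambda(1+|\xi|+|\xi'|)^{p-1-\kappa}|\xi-\xi'|^{\kappa}.
\end{aligned}
\end{equation}
Its law is invariant under translations by $\Z^d$, and its restrictions to any two sets at distance at least $1$ are independent. We assume no regularity in $x$ and no variational structure. Given a ball $B_\rho$ centered at the origin and a function $g$, we compare the solutions $u,\bar u\in g+W_0^{1,p}(B_\rho)$ of
\begin{equation}
\label{eq:dirichlet}
\dv a(x,\nabla u)=0,\qquad\qquad \dv\bar a(\nabla\bar u)=0,
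\end{equation}
where $\bar a$ is the homogenized operator. We want to know how large $\rho$ must be, in terms of $\Lambda$, for the two solutions and their fluxes to be close.

Two lines of work come close to this question. The high contrast theory \cite{AK25,Lau26,AKL26} is linear: it summarizes the medium in a cube by coarse-grained matrices, which exist because the energy is a quadratic form. The nonlinear theory keeps the contrast fixed. It covers quadratic growth \cite{AS16,AM16,FN21} and non-degenerate operators of $p$-growth \cite{CG23}; see \cite{KS25} for periodic operators of $p$-Laplace type. These arguments use an iteration over scales or a Meyers estimate, and what they gain per scale tends to zero as $\Lambda\to\infty$. Even for linear equations, tracking constants through such arguments gives a length that is exponential in a power of $\Lambda$ \cite{AK25}. We know of no earlier subexponential bound for nonlinear equations.

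We prove a polynomial bound by an argument that has a parallel in statistics. In their analysis of $p$-norm regression, El Hanchi and Erdogdu \cite{EE23} also had to do without quadratic structure. They used the fact that the empirical loss need only be bounded \emph{from below}. Its summands can therefore be truncated, after which a one-sided tail inequality gives a uniform bound under weak moment assumptions. We regard a gradient $e$ and a divergence-free field $j$ as a predictor, the blocks of the medium as independent samples, and $|j-a(x,e)|^{p'}$ as the loss, where $p'=p/(p-1)$. Solutions are the predictors of zero loss. A uniform lower bound on the truncated empirical risk then rules out solutions whose large-scale behavior is incompatible with $\bar a$. This takes place at a single scale, so factors of $\Lambda$ are not compounded.

The truncation is harmless as long as no single block carries a noticeable share of the energy of a solution. Proving this with an exponent that does not depend on $\Lambda$ leads to three cases. For $p<d$ and for $p>d$ there are deterministic arguments. For $p=d$ we use the randomness a second time, and deform a medium of bounded contrast into the given one in $O(\log\Lambda)$ steps, each costing a constant factor in length. Section \ref{sec:results} contains the statements and Section \ref{sec:proofs} the proofs, with supporting lemmas proved in the appendices.

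\textbf{Notation.} We write $Q_R:=(0,R)^d$. Cubes have sides parallel to the axes, and lattice cubes have integer vertices. The average over a set $V$ is $\avg{\cdot}_V$, and $\norm{v}_{r,V}:=\avg{|v|^r}_V^{1/r}$; we drop $V$ when it is clear. The constants $c,C>0$ depend only on $d$, $p$, and whichever of the parameters $\sigma,\beta,\Gamma$ below are in force. They never depend on $\Lambda$. \emph{The letter $K$ stands for a quantity of the form $C\Lambda^C$.} All of these may change from line to line.

\section{Main results}
\label{sec:results}

Section \ref{subsec:defs} defines the two notions on which the analysis rests. Section \ref{subsec:background} recalls the qualitative theory and the linear results, and Section \ref{subsec:results} states our theorems.

\subsection{Monotonicity defect and energy spreading}
\label{subsec:defs}

For $\zeta=(\xi,q)\in\R^d\times\R^d$, define
\[
[\zeta]:=\xi\cdot q,\qquad\qquad w(\zeta):=1+|\xi|^p+|q|^{p'}.
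\]
A \emph{pair} on a domain $V$ is a field $f=(e,j)$, where $e=\nabla u$ for some $u\in W^{1,p}(V)$ and $j\in L^{p'}(V;\R^d)$ is divergence-free. It is a \emph{solution} if $j=a(x,e)$ almost everywhere. By \eqref{eq:class} and Young's inequality, a solution satisfies, pointwise and for every $\zeta\in\R^{2d}$,
\begin{equation}
\label{eq:basic}
[f]\ge0,\qquad w(f)\le K(1+[f]),\qquad [f-\zeta]\ge K^{-1}w(f)-Kw(\zeta).
\end{equation}

Let $\G:=\{(\xi,\bar a(\xi)):\xi\in\R^d\}$. Tartar's method of oscillating test functions \cite{Tar09} proves homogenization by showing that large-scale averages of $[f-\zeta]$ are asymptotically nonnegative for $\zeta\in\G$. We measure the failure of this in a cube $Q$ by the \emph{monotonicity defect}
\[
J(Q,\zeta):=\sup\bigl\{-\avg{[f-\zeta]}_Q : f\text{ is a solution on }Q\bigr\},
\]
a relative of the subadditive quantities of \cite{AM16,AKM19}. Solutions depend continuously on their boundary values, so a countable supremum suffices and $J$ is measurable. By \eqref{eq:basic} and comparison with $f=0$, we have $|J(Q,\zeta)|\le Kw(\zeta)$, and the supremum may be restricted to solutions with $\avg{w(f)}_Q\le Kw(\zeta)$. Restricting solutions to disjoint cubes $Q^1,Q^2,\dots\subset Q$ gives
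\begin{equation}
\label{eq:subadd}
J(Q,\zeta)\le\sum_i\frac{|Q^i|}{|Q|}J(Q^i,\zeta)_++Kw(\zeta)\Bigl(1-\sum_i\frac{|Q^i|}{|Q|}\Bigr).
\end{equation}

Now let $\ell$ be a power of two, $R:=\ell^2$ and $Q_R^+:=(-R,2R)^d$. Divide $Q_R$ into $\ell^d$ cubes of side $\ell$, called \emph{blocks}. We say that the medium \emph{spreads energy with exponent $\beta\in(0,1]$} if for every such $\ell$ there is an event $\mathcal G$, with $\Prob(\mathcal G^c)\le\Lambda\ell^{-\beta}$, on which
\begin{equation}
\label{eq:spread}
\int_Pw(h)\le\Lambda\ell^{-\beta}\int_{Q_R^+}w(h)\qquad\text{for every block $P$ and every solution $h$ on $Q_R^+$.}
\end{equation}
Since \eqref{eq:class} remains true when $\Lambda$ is increased, it will be enough to verify this property with $K$ in place of $\Lambda$.

\subsection{Background}
\label{subsec:background}

The qualitative theory goes back to Dal Maso and Modica \cite{DM86}. We need only the following consequence of it, which may be taken as the definition of $\bar a$. (A uniform random shift reduces $\Z^d$-stationarity to $\R^d$-stationarity in this statement.)

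\begin{theorem}[Chapter 3, \cite{Pan97}]
\label{thm:qual}
There is a deterministic map $\bar a:\R^d\to\R^d$ such that, for every $\xi\in\R^d$, the solution $(e,j)$ on $Q_S$ with boundary values $x\mapsto\xi\cdot x$ satisfies $\avg{j}_{Q_S}\to\bar a(\xi)$ almost surely as $S\to\infty$.
\end{theorem}

For comparison with our results, we recall the form that the linear estimates take.

\begin{theorem}[Theorem A, \cite{AK25}]
\label{thm:linear}
Assume that $p=2$ and that $a(x,\cdot)$ is linear. For every $\delta>0$, there are a constant $C(\delta,d)$ and a random length $\mathcal X$ with
\[
\Prob\bigl(\mathcal X\ge t\exp(C(\delta,d)\log^2\Lambda)\bigr)\le\exp(-t^d)\qquad\text{for all }t\ge1,
\]
such that the following holds. If $\rho\ge\mathcal X$ and \eqref{eq:dirichlet} is posed on the ellipsoid of size $\rho$ adapted to $\bar a$, then $\norm{u-\bar u}_2\le\delta\rho\norm{\nabla g}_2$.
\end{theorem}

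The main result of \cite{AKL26} lowers the length scale to a fixed power of the contrast. We use neither of these two results in our proofs.

\subsection{Results}
\label{subsec:results}

Away from the conformal exponent, the assumptions of Section \ref{sec:intro} suffice.

\begin{theorem}
\label{thm:main}
Let $p\neq d$ and $\sigma\in(0,d)$. There are $\alpha>0$ and $C<\infty$, depending only on $(d,p,\sigma)$, such that for all $R,L\ge1$ the following holds with probability at least $1-C\exp(-R^\sigma)$. For every $\rho\ge R$, every $L$-Lipschitz function $g$, and every vector field $\Psi$ with $|\Psi|+\rho|\nabla\Psi|\le1$, the solutions of \eqref{eq:dirichlet} satisfy
\begin{equation}
\label{eq:main}
\frac{\norm{u-\bar u}_{p,B_\rho}}{\rho L}+\frac{\bigl|\avg{\Psi\cdot(a(\cdot,\nabla u)-\bar a(\nabla\bar u))}_{B_\rho}\bigr|}{L^{p-1}}\le C\Lambda^C\rho^{-\alpha}.
\end{equation}
\end{theorem}

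Accuracy $\delta$ is thus reached at the length $(C\Lambda^C/\delta)^{1/\alpha}$, which is polynomial in both $\Lambda$ and $1/\delta$. In dimensions $d\ge3$, the theorem covers all Lipschitz, strongly monotone operators with $a(x,0)=0$, linear or not.

At $p=d$ we need an assumption on how the contrast enters. A \emph{weight} is a $\Z^d$-stationary field $A$ of $d\times d$ matrices with a unit range of dependence, such that $A$ and $A^{-1}$ are bounded by a deterministic constant.

\begin{theorem}
\label{thm:conformal}
Let $p=d$. Assume that there are $\Gamma\ge1$ and a weight $A$, jointly stationary with $a$, such that the operator norms of $A$ and $A^{-1}$ are at most $\Lambda$ and
\begin{equation}
\label{eq:weight}
|A(x)\xi|^p+|A(x)^{-T}a(x,\xi)|^{p'}\le\Gamma\bigl(\xi\cdot a(x,\xi)+\Lambda\bigr)\qquad\text{for all }x,\xi.
\end{equation}
Then the conclusion of Theorem \ref{thm:main} holds, with $\alpha$ and $C$ depending only on $(d,\sigma,\Gamma)$.
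\end{theorem}

Suppose that $a=c(x)a_0(x,\xi)$, where $\Lambda^{-1}\le c\le\Lambda$ and $a_0$ has bounded contrast. Then \eqref{eq:weight} holds with $A=c^{1/p}I$ and $\Gamma$ independent of $\Lambda$. It also holds, with $\Gamma=2$, for the weighted $p$-Laplacian. For that operator we therefore have a complete answer.

\begin{corollary}
\label{cor:plap}
Let $d\ge2$ and $p\in(1,\infty)$. Let $A$ be a weight with $|A|,|A^{-1}|\le\Lambda$, and let $a(x,\xi)=|A(x)\xi|^{p-2}A(x)^TA(x)\xi$. Then the conclusion of Theorem \ref{thm:main} holds.
\end{corollary}

Indeed, this operator satisfies \eqref{eq:class} with $K$ in place of $\Lambda$.

Some power of $\Lambda$ is necessary. Take $A=\operatorname{diag}(\Lambda,b(x_2),1,\dots,1)$, where $b$ is $1$-periodic and equals $1$ and $2$ on the two halves of a period, and take $g=x_2$. The second component of the homogenized flux is $\avg{b^{-p'}}^{1-p}$, which is strictly smaller than $\avg{b^p}$. On the other hand, $\norm{A\nabla u}_p\le2$ gives $\norm{\partial_1u}_p\le2/\Lambda$, so $\norm{u-g}_p\le C\rho/\Lambda$. For any smooth periodic $q=q(x_2)$, Young's inequality gives
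\[
\avg{\nabla g\cdot a(\cdot,\nabla u)}=\avg{|A\nabla u|^p}\ge\avg{pq-(p-1)|q/b|^{p'}}-p\avg{q'(u-g)}.
\]
Fixing $q$ close to $b^p$ in $L^{p'}$, we see that the flux error is at least $c$ whenever $C\le\rho\le\Lambda/C$.

We have not tried to find the best power. We also leave open the case of systems, and the case $p=d$ without \eqref{eq:weight}. The linear results of \cite{AK25,AKL26} allow degenerate coefficients, and a large skew-symmetric part in the plane, so they are not contained in ours.

\section{Proofs}
\label{sec:proofs}

Both theorems follow from the next two propositions once we know that the medium spreads energy.

\begin{proposition}
\label{prop:defect}
Assume that the medium spreads energy with exponent $\beta$. There is $\alpha_0=\alpha_0(d,p,\beta)>0$ such that, for every $\zeta\in\G$ and every power of four $R$,
\[
\E J(Q_R,\zeta)_+\le Kw(\zeta)R^{-\alpha_0}.
\]
\end{proposition}

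\begin{proposition}
\label{prop:convert}
The conclusion of Proposition \ref{prop:defect} implies that of Theorem \ref{thm:main}, with $\alpha$ and $C$ depending only on $(d,p,\sigma,\beta)$.
\end{proposition}

Proposition \ref{prop:convert} is a quantitative version of Minty's monotonicity argument, and we prove it in Appendix \ref{app:convert}. Proposition \ref{prop:defect} is where regression enters.

\subsection{Proof of Proposition \ref{prop:defect}}

We use three lemmas. The first reduces our space of predictors to a finite-dimensional one. On a cube $Q$ of side $R$, let $\Pi_m$ denote averaging over the $2^{md}$ dyadic subcubes of generation $m$, and define
\[
\wn{v}_r:=\sum_{m\ge0}2^{-m/2}\norm{\Pi_mv}_r.
\]
Since averaging contracts $L^r$, we have for every $m\ge0$
\begin{equation}
\label{eq:weaknorm}
\wn{v}_r\le C\bigl(\norm{\Pi_mv}_r+2^{-m/2}\norm{v}_r\bigr).
\end{equation}
The following is an $L^p$ version of the multiscale inequalities of \cite{AKM19,AK25}; see Appendix \ref{app:divcurl}.

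\begin{lemma}
\label{lem:divcurl}
Let $u\in W^{1,p}(Q)$ have mean zero, let $j\in L^{p'}(Q;\R^d)$, and let $\psi$ be a vector field with $|\psi|+R|\nabla\psi|\le1$. Then
\[
\norm{u}_p\le CR\wn{\nabla u}_p,\qquad|\avg{\psi\cdot j}|\le C\wn{j}_{p'},\qquad|\avg{u\,\psi\cdot j}|\le CR\wn{\nabla u}_p\wn{j}_{p'}.
\]
\end{lemma}

For $t\in(0,1]$, fix a cutoff $\varphi_t\in C_c^\infty(Q;[0,1])$ that equals $1$ outside a set of measure $Ct|Q|$ and satisfies $|\nabla^i\varphi_t|\le C(tR)^{-i}$ for $i=1,2$. For a pair $(e,j)=(\nabla u,j)$ we have $\avg{\varphi_te\cdot j}=-\avg{u\nabla\varphi_t\cdot j}$, and so
\begin{equation}
\label{eq:divcurl}
|\avg{\varphi_t\,e\cdot j}|\le Ct^{-2}\wn{e}_p\wn{j}_{p'}.
\end{equation}

The second lemma supplies a reference solution. It plays the role of the population minimizer in regression, and we need to know only expectations of it. Its proof is in Appendix \ref{app:abar}.

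\begin{lemma}
\label{lem:reference}
Let $\zeta\in\G$, $R\in\mathbb N$ and $\varepsilon>0$. On some probability space there are a copy of the medium and a solution $h$ on $Q_R^+$ such that, for every unit lattice cube $P\subset Q_R^+$,
\[
\E\avg{w(h)}_P\le Kw(\zeta),\qquad|\E\avg{h}_P-\zeta|\le\varepsilon,\qquad\E\avg{[h]}_P\le[\zeta]+\varepsilon.
\]
\end{lemma}

The third is the functional Hoeffding inequality. It is analogous to the lower tail bound for quadratic forms used in \cite{EE23}.

\begin{lemma}[Theorem 3.26, \cite{Wai19}]
\label{lem:tail}
Let $X_1,\dots,X_N$ be independent processes indexed by a countable set, with $0\le X_i(f)\le c_i(f)$ for deterministic $c_i(f)$. Put $F:=\inf_fN^{-1}\sum_iX_i(f)$ and $v:=\sup_fN^{-1}\sum_ic_i(f)^2$. Then $\Prob(F\le\E F-x)\le\exp(-Nx^2/(4v))$ for all $x\ge0$.
\end{lemma}

We now prove the proposition. Let $Q=Q_R$ with $R=\ell^2$; we may assume that $\ell\ge2$. Write $\zeta=(\xi,q)$. Choose $D=Kw(\zeta)$ so that the supremum defining $J(Q,\zeta)$ may be restricted to solutions in the deterministic set
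\[
\mathcal K:=\bigl\{\text{pairs $f$ on $Q$ with $[f]\ge0$ a.e.\ and $\avg{w(f)}\le D$}\bigr\}.
\]
Let $k=2^m$ be the largest power of two with $k^{d+1}\le\ell^{\beta/4}$, and set
\[
n:=\ell^{\beta/2},\qquad t:=k^{-1/6},\qquad\varphi:=\varphi_t.
\]
The range of $\Pi_m$ has dimension $dk^d$. By the volume bound on covering numbers and \eqref{eq:weaknorm}, we can partition $\mathcal K$ into at most $(3k)^{2dk^d}\le\exp(C\ell^{\beta/4})$ \emph{classes}, such that any two pairs $(e,j)$ and $(\tilde e,\tilde\jmath)$ in one class satisfy
\begin{equation}
\label{eq:classes}
\wn{e-\tilde e}_p\le Ct^3D^{1/p},\qquad\wn{j-\tilde\jmath}_{p'}\le Ct^3D^{1/p'}.
\end{equation}

\emph{Step 1: a lower bound on the truncated empirical risk.} Let $P_1,\dots,P_N$ be the blocks, so that $N=\ell^d$. Let $P_i^\circ\subset P_i$ be the cube of side $\ell-1$ with the same lowest corner. These cubes are at distance at least $1$ from one another. The rest of $Q$, which we call $Z$, is a union of unit lattice cubes up to a null set, and $|Z|\le d|Q|/\ell$. For $f=(e,j)\in\mathcal K$, define
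\[
Y_i(f):=\frac1{|P_i|}\int_{P_i^\circ}|j-a(x,e)|^{p'},\qquad T(f):=\frac1N\sum_{i=1}^N\min\Bigl\{Y_i(f),\frac{ND}n\Bigr\}.
\]
For a class $\mathcal C$, put $F_{\mathcal C}:=\inf_{f\in\mathcal C}T(f)$. As $T$ is continuous on $L^p\times L^{p'}$, this is an infimum over a countable set. The processes $Y_i$ are independent, and $Y_i(f)\le K\avg{w(f)}_{P_i}$. Hence Lemma \ref{lem:tail} applies with $c_i(f)=\min\{K\avg{w(f)}_{P_i},ND/n\}$ and $v\le KD^2N/n$. It gives
\[
\Prob(F_{\mathcal C}=0)\le\exp\Bigl(-\frac{n(\E F_{\mathcal C})^2}{KD^2}\Bigr).
\]
Let $\tau:=K\ell^{-\beta/8}$ with $K$ large enough, and call a class \emph{plausible} if $\E F_{\mathcal C}\le\tau D$. If a class contains a solution, then $F_{\mathcal C}=0$. By a union bound, with probability at least $1-\exp(-\ell^{\beta/4})$, every solution in $\mathcal K$ belongs to a plausible class.

\emph{Step 2: plausible classes are nearly monotone with respect to $\zeta$.} We claim that every $f=(e,j)$ in a plausible class $\mathcal C$ satisfies
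\begin{equation}
\label{eq:claim}
\avg{\varphi[f-\zeta]}\ge-KD\ell^{-c}.
\end{equation}
This is a deterministic statement, so we may fix $f$ and test it against a fresh copy of the medium. Take the copy and the solution $h=(e',j')$ given by Lemma \ref{lem:reference}. Put $H:=D+\avg{w(h)}_{Q_R^+}$, so that $\E H\le KD$.

Consider a realization in $\mathcal G$, and choose $\tilde f=(\tilde e,\tilde\jmath)\in\mathcal C$ with $T(\tilde f)\le F_{\mathcal C}+\tau D$. Let $E$ be the union of $Z$ and of the blocks where the truncation is active, that is, where $Y_i(\tilde f)>ND/n$. Since $\sum_iY_i(\tilde f)\le KND$, there are at most $Kn$ such blocks. By \eqref{eq:spread},
\[
\avg{\mathbf 1_Ew(h)}\le X:=\avg{\mathbf 1_Zw(h)}+K\ell^{-\beta/2}H,\qquad\text{and}\qquad\E X\le KD\ell^{-\beta/2}.
\]
Outside $E$, the monotonicity of $a$ gives $[\tilde f-h]\ge-|\tilde e-e'|\,|\tilde\jmath-a(x,\tilde e)|$. Moreover, $\avg{\mathbf 1_{Q\setminus E}|\tilde\jmath-a(\cdot,\tilde e)|^{p'}}\le T(\tilde f)$. On $E$, we use $[\tilde f]\ge0$ and $[h]\ge0$ to get $[\tilde f-h]\ge-|\tilde e||j'|-|e'||\tilde\jmath|$. H\"older's inequality therefore yields
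\[
\avg{\varphi[\tilde f-h]}\ge-C(F_{\mathcal C}+\tau D)^{1/p'}H^{1/p}-D^{1/p}X^{1/p'}-D^{1/p'}X^{1/p}.
\]
We can replace $\tilde f$ by $f$ at a small cost. Indeed, by \eqref{eq:divcurl} and \eqref{eq:classes},
\[
\bigl|\avg{\varphi[\tilde f-h]}-\avg{\varphi[f-h]}\bigr|=\bigl|\avg{\varphi(\tilde e-e)\cdot(\tilde\jmath-j')}+\avg{\varphi(e-e')\cdot(\tilde\jmath-j)}\bigr|\le CtH.
\]
The resulting lower bound on $\avg{\varphi[f-h]}$ does not involve $\tilde f$, so no measurable choice is needed. Outside $\mathcal G$, we apply \eqref{eq:basic} to $h$ and get $\avg{\varphi[f-h]}\ge-KD$. Taking expectations and using H\"older's inequality once more, we obtain
\begin{equation}
\label{eq:lower}
\E\avg{\varphi[f-h]}\ge-KD\bigl(\tau^{1/p'}+\ell^{-\beta/(2p')}+\ell^{-\beta/(2p)}+t+\ell^{-\beta}\bigr)\ge-KD\ell^{-c}.
\end{equation}
On the other hand, $f$ is deterministic, so
\[
\E\avg{\varphi[f-h]}-\avg{\varphi[f-\zeta]}=-\avg{\varphi\,e\cdot(\E j'-q)}-\avg{\varphi(\E e'-\xi)\cdot j}+\E\avg{\varphi[h]}-\avg{\varphi}[\zeta].
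\]
The field $\E h-\zeta$ is a pair. The dyadic cubes of generation $m$ are lattice cubes, so $|\Pi_m(\E h-\zeta)|\le\varepsilon$. By \eqref{eq:weaknorm} and \eqref{eq:divcurl}, the first two terms on the right are at most $KDt+o(1)$ as $\varepsilon\to0$. Since $[h]\ge0$ and $\varphi\le1$, the last two add up to at most $\avg{1-\varphi}[\zeta]+\varepsilon\le CDt+\varepsilon$. Together with \eqref{eq:lower}, this proves \eqref{eq:claim}.

\emph{Step 3: conclusion.} On the event of Step 1, every solution $f\in\mathcal K$ satisfies \eqref{eq:claim}. It also satisfies $\avg{(1-\varphi)[f-\zeta]}\ge-KDt$, by \eqref{eq:basic}. Thus $J(Q,\zeta)\le KD\ell^{-c}$ on that event. Since $J(Q,\zeta)\le KD$ always, the proposition follows. \qed

\subsection{Proof of Theorem \ref{thm:main}}

It remains to show that the medium spreads energy. The usual tools for this are H\"older continuity and higher integrability, but their exponents vanish as $\Lambda\to\infty$. When $p\neq d$, we can use the mismatch in scaling between energy and volume instead. For $p<d$ this requires only local boundedness, whose constant is polynomial in $\Lambda$. For $p>d$ it requires only Morrey's inequality. The details are in Appendix \ref{app:decay}.

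\begin{lemma}
\label{lem:decay}
Let $p\neq d$. Put $\beta:=\min\{1,d-p\}$ if $p<d$, and $\beta:=1-d/p$ if $p>d$. For every map $a$ with $a(x,0)=0$ that satisfies \eqref{eq:class}, every solution $h$ on a ball $B_R(x_0)$, and every $\rho\in(0,R]$,
\[
\int_{B_\rho(x_0)}w(h)\le K\Bigl(\frac\rho R\Bigr)^\beta\int_{B_R(x_0)}w(h).
\]
\end{lemma}

Let $x_0$ be the center of a block. The block lies in $B_{\sqrt d\,\ell}(x_0)$, and $B_R(x_0)\subset Q_R^+$. So \eqref{eq:spread} holds surely with $K$ in place of $\Lambda$, the case $\ell<\sqrt d$ being trivial. Propositions \ref{prop:defect} and \ref{prop:convert} finish the proof. \qed

\medskip
A bound on the share of energy in one cell is also the starting point of the concentration estimates for $p$-energies on nested fractals in \cite{CJQ26}.

\subsection{Proof of Theorem \ref{thm:conformal}}
\label{subsec:conformal}

At $p=d$ the energy is scale invariant, and the exponent in Lemma \ref{lem:decay} vanishes. We will show that above a polynomial length, the weight acts as if it had bounded contrast. To express this we use $L^p$ analogues of the coarse-grained ellipticity constants and the adapted geometry of \cite{AK25}.

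Let $A$ be any weight. A \emph{cell} is a bounded open convex polytope with rational vertices. For a cell $V$, define as in \cite{AS16}
\[
\nu(V,\xi):=\max_j\Bigl\langle\xi\cdot j-\tfrac1{p'}|A^{-T}j|^{p'}\Bigr\rangle_V,\qquad\mu(V,q):=\max_e\Bigl\langle q\cdot e-\tfrac1p|Ae|^p\Bigr\rangle_V,
\]
where $j$ ranges over divergence-free fields and $e$ over gradients on $V$. Both are subadditive: their value on $V$ is at most the volume-weighted average of their values on a partition of $V$. By convex duality, $\nu(V,\xi)$ is the minimum of $\avg{|A(\xi+\nabla v)|^p}_V/p$ over $v\in W_0^{1,p}(V)$. In particular, $\nu(V,\xi)+\mu(V,q)\ge\xi\cdot q$.

Define a norm $\bar N$ by $\bar N(\xi)^p/p:=\lim_{S\to\infty}\E\nu(Q_S,\xi)$, and let $\bar N^*$ be its dual. By tiling, the limit is unchanged if $Q_S$ is replaced by $MQ_S$ for an invertible integer matrix $M$. Subadditivity and the last inequality show that, for every lattice cube $V$,
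\begin{equation}
\label{eq:annealed}
\E\nu(V,\xi)\ge\bar N(\xi)^p/p,\qquad\E\mu(V,q)\ge\bar N^*(q)^{p'}/p'.
\end{equation}
Let $\theta(V)$ be the smallest constant such that every pair $(e,j)$ on $V$ satisfies
\[
\bar N(\avg{e}_V)\le\theta(V)\norm{Ae}_{p,V},\qquad\bar N^*(\avg{j}_V)\le\theta(V)\norm{A^{-T}j}_{p',V}.
\]
For cells $V\subset W$, let $\varrho_W(V)$ be the supremum of those $t$ for which $V$ contains a translate of $tW$. Put
\[
s:=\frac1{pp'},\qquad\chi:=\frac{2d}s,\qquad\Theta(W):=\sup_{V\subset W}\varrho_W(V)^s\,\theta(V).
\]
The quantities $\theta$ and $\Theta$ do not change when $A$ is multiplied by a positive constant. They are also invariant under a change of variables $x=My$ with $M$ an invertible integer matrix, which sends $(e,j,A)$ to $(M^Te,M^{-1}j,AM^{-T})$. We call a weight \emph{normalized} if $|\xi|/(3d^{3/2})\le\bar N(\xi)\le|\xi|$ for all $\xi$.

The next lemma says that any bound on $\Theta$ improves to a universal one after a bounded number of scales. Its constants do not depend on the bounds on $A$ and $A^{-1}$. The proof is in Appendix \ref{app:conformal}.

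\begin{lemma}
\label{lem:step}
There is $C_0=C_0(d,p)\ge2$, and for every $H\ge1$ there is $m_*=m_*(H,d,p)$, such that for every normalized weight and every $\rho\in\mathbb N$,
\[
\norm{\Theta(Q_\rho)}_{L^\chi(\Prob)}\le H\quad\Longrightarrow\quad\norm{\Theta(Q_{2^m\rho})}_{L^\chi(\Prob)}\le C_0\ \text{ for all }m\ge m_*.
\]
\end{lemma}

The dependence of $m_*$ on $H$ is poor, so we cannot take $H$ to be a power of $\Lambda$. We raise the contrast gradually instead, and only ever apply the lemma with a universal $H$.

\begin{proposition}
\label{prop:deform}
Let $A$ be a weight with $|A|,|A^{-1}|\le\Lambda$. There is an integer matrix $M$, with $|M|\le K$ and $|M^{-1}|\le1$, such that $y\mapsto\Lambda A(My)M^{-T}$ is a normalized weight satisfying $\norm{\Theta(Q_\rho)}_{L^\chi(\Prob)}\le C_0$ for every power of two $\rho\ge K$.
\end{proposition}

\begin{proof}
Let $n:=\lceil2\log_2\Lambda\rceil+1$. Define the weights
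\[
A_i:=(A^TA+4^{-i}\Lambda^2I)^{1/2}\quad(0\le i<n),\qquad A_n:=A,
\]
and use the subscript $i$ for the quantities attached to $A_i$. We have $|A_{i+1}\xi|\le|A_i\xi|\le2|A_{i+1}\xi|$. The same then holds for the norms $\bar N_i$, and so $\Theta_{i+1}\le2\Theta_i$. Since $\Lambda|\xi|\le|A_0\xi|\le2\Lambda|\xi|$, we also have $\Theta_0\le2$.

By John's theorem, there is a matrix $T_i$ with $\bar N_i(\xi)\le|T_i\xi|\le\sqrt d\,\bar N_i(\xi)$. Define $M_i^T$ by rounding the entries of $2d\Lambda T_i$ to the nearest integers. The rounding error has norm at most $d/2$, and $\bar N_i(\xi)\ge|\xi|/\Lambda$ by Jensen's inequality. Hence
\[
|\xi|\le\Lambda\bar N_i(\xi)\le|M_i^T\xi|\le3d^{3/2}\Lambda\bar N_i(\xi).
\]
It follows that $y\mapsto\Lambda A_i(M_iy)M_i^{-T}$ is a normalized weight. Indeed, it is stationary because $M_i\Z^d\subset\Z^d$, and it has a unit range of dependence because $|M_i^{-1}|\le1$.

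Put $W_i(\rho):=M_i(-\rho,\rho)^d$. The support functions of $W_i(1)$ and $W_{i+1}(1)$ are comparable up to a dimensional constant. So there is a power of two $b=b(d)$ with
\[
W_i(\rho/b^2)\subset W_{i+1}(\rho/b)\subset W_i(\rho).
\]
The definition of $\Theta$ then gives
\[
\Theta_{i+1}(W_{i+1}(\rho/b))\le2b^{2s}\,\Theta_i(W_i(\rho)).
\]
Take $H:=2b^{2s}C_0$ in Lemma \ref{lem:step}, enlarge $m_*$ so that $2^{m_*}\ge b$, and set $\rho_i:=b(2^{m_*}/b)^i$. We claim that $\norm{\Theta_i(W_i(\rho))}_{L^\chi(\Prob)}\le C_0$ for all powers of two $\rho\ge\rho_i$. This is true for $i=0$. If it is true for $i$, the last display gives $\norm{\Theta_{i+1}(W_{i+1}(\rho_i/b))}_{L^\chi(\Prob)}\le H$. Lemma \ref{lem:step}, applied in the variables $y=M_{i+1}^{-1}x$, then gives the claim for $i+1$. Finally $\rho_n\le C^{n+1}\le K$, so we may take $M:=M_n$.
\end{proof}

With bounded coarse-grained contrast in hand, Widman's hole-filling argument \cite{Wid71} gains a fixed factor at most scales. We carry this out in Appendix \ref{app:conformal}.

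\begin{lemma}
\label{lem:hole}
Under the assumptions of Theorem \ref{thm:conformal}, and with $K$ in place of $\Lambda$, the medium spreads energy with an exponent $\beta=\beta(d,\Gamma)>0$.
\end{lemma}

Theorem \ref{thm:conformal} follows from this lemma and Propositions \ref{prop:defect} and \ref{prop:convert}. (In Lemma \ref{lem:reference}, the copy of the medium now includes $A$.) \qed

\begin{thebibliography}{AKPS19}
\small
\bibitem[AKPS19]{AKPS19} D. Adil, R. Kyng, R. Peng and S. Sachdeva. Iterative refinement for $\ell_p$-norm regression. \emph{SODA}, 2019.
\bibitem[AK25]{AK25} S. Armstrong and T. Kuusi. Renormalization group and elliptic homogenization in high contrast. \emph{Invent. Math.}, 2025. arXiv:2405.10732.
\bibitem[AKL26]{AKL26} S. Armstrong, T. Kuusi and A. Loher. Homogenization at a polynomial scale in high contrast. arXiv:2609.27647, 2026.
\bibitem[AKM19]{AKM19} S. Armstrong, T. Kuusi and J.-C. Mourrat. \emph{Quantitative Stochastic Homogenization and Large-Scale Regularity}. Springer, 2019.
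\bibitem[AM16]{AM16} S. Armstrong and J.-C. Mourrat. Lipschitz regularity for elliptic equations with random coefficients. \emph{Arch. Ration. Mech. Anal.} 219, 2016.
\bibitem[AS16]{AS16} S. Armstrong and C. Smart. Quantitative stochastic homogenization of convex integral functionals. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 49, 2016.
\bibitem[Bog79]{Bog79} M. E. Bogovski\u{\i}. Solution of the first boundary value problem for the equation of continuity of an incompressible medium. \emph{Soviet Math. Dokl.} 20, 1979.
\bibitem[CJQ26]{CJQ26} S. Cao, H. Jiao and H. Qiu. Stochastic homogenization of $p$-resistance forms on nested fractals. arXiv:2611.13724, 2026.
\bibitem[CG23]{CG23} N. Clozeau and A. Gloria. Quantitative nonlinear homogenization: control of oscillations. \emph{Arch. Ration. Mech. Anal.} 247, 2023.
\bibitem[DM86]{DM86} G. Dal Maso and L. Modica. Nonlinear stochastic homogenization and ergodic theory. \emph{J. Reine Angew. Math.} 368, 1986.
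\bibitem[EE23]{EE23} A. El Hanchi and M. A. Erdogdu. Optimal excess risk bounds for empirical risk minimization on $p$-norm linear regression. \emph{NeurIPS}, 2023.
\bibitem[FN21]{FN21} J. Fischer and S. Neukamm. Optimal homogenization rates in stochastic homogenization of nonlinear uniformly elliptic equations and systems. \emph{Arch. Ration. Mech. Anal.} 242, 2021.
\bibitem[GO11]{GO11} A. Gloria and F. Otto. An optimal variance estimate in stochastic homogenization of discrete elliptic equations. \emph{Ann. Probab.} 39, 2011.
\bibitem[HS66]{HS66} P. Hartman and G. Stampacchia. On some non-linear elliptic differential-functional equations. \emph{Acta Math.} 115, 1966.
\bibitem[KS25]{KS25} L. Koch and M. Sch\"affner. Regularity for monotone operators and applications to homogenization of $p$-Laplace type equations. arXiv:2504.18401, 2025.
\bibitem[Lau26]{Lau26} A. Lau. Coarse-graining and quantitative stochastic homogenization of parabolic equations in high contrast. arXiv:2604.07528, 2026.
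\bibitem[Pan97]{Pan97} A. Pankov. \emph{$G$-Convergence and Homogenization of Nonlinear Partial Differential Operators}. Kluwer, 1997.
\bibitem[Tar09]{Tar09} L. Tartar. \emph{The General Theory of Homogenization}. Springer, 2009.
\bibitem[Wai19]{Wai19} M. J. Wainwright. \emph{High-Dimensional Statistics}. Cambridge University Press, 2019.
\bibitem[Wid71]{Wid71} K.-O. Widman. H\"older continuity of solutions of elliptic systems. \emph{Manuscripta Math.} 5, 1971.
\bibitem[Yur86]{Yur86} V. V. Yurinski\u{\i}. Averaging of symmetric diffusion in a random medium. \emph{Sibirsk. Mat. Zh.} 27, 1986.
\end{thebibliography}

\appendix

\section{Properties of the homogenized operator}
\label{app:abar}

We need to know that $\bar a$ inherits the structure of $a$ with polynomial constants. We use two forms of H\"older's inequality, valid for any finite measure. With $b:=1+|e|+|e'|$ and $0<\varkappa\le p-1$,
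\begin{equation}
\label{eq:holder}
\norm{e-e'}_p^\gamma\le\norm{b}_p^{\gamma-p}\,\bigl\lVert b^{p-\gamma}|e-e'|^\gamma\bigr\rVert_1,\qquad
\bigl\lVert b^{p-1-\varkappa}|e-e'|^\varkappa\bigr\rVert_{p'}\le\norm{b}_p^{p-1-\varkappa}\norm{e-e'}_p^\varkappa.
\end{equation}

\begin{lemma}
\label{lem:abar}
We have $\bar a(0)=0$, and $\bar a$ satisfies \eqref{eq:class} with $(K,\kappa/\gamma)$ in place of $(\Lambda,\kappa)$. In particular, $w(\xi,\bar a(\xi))\le K(1+|\xi|^p)$.
\end{lemma}

\begin{proof}
Let $f_\xi=(e_\xi,j_\xi)$ be the solution on $Q_S$ with boundary values $\xi\cdot x$. Then $f_0=0$, $\avg{e_\xi}=\xi$, and
\begin{equation}
\label{eq:affine}
\avg{[f_\xi-f_{\xi'}]}=(\xi-\xi')\cdot\avg{j_\xi-j_{\xi'}}.
\end{equation}
Taking $\xi'=0$ and using \eqref{eq:basic} gives $\avg{w(f_\xi)}\le K(1+|\xi|^p)$. Put $b_0:=1+|\xi|+|\xi'|$. By \eqref{eq:class}, \eqref{eq:holder} and \eqref{eq:affine},
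\[
|\xi-\xi'|^\gamma\le\norm{e_\xi-e_{\xi'}}_p^\gamma\le Kb_0^{\gamma-p}(\xi-\xi')\cdot\avg{j_\xi-j_{\xi'}}\le Kb_0^{\gamma-1}|\xi-\xi'|.
\]
The second inequalities in \eqref{eq:class} and \eqref{eq:holder} now give $|\avg{j_\xi-j_{\xi'}}|\le Kb_0^{p-1-\kappa/\gamma}|\xi-\xi'|^{\kappa/\gamma}$. We let $S\to\infty$ and apply Theorem \ref{thm:qual}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:reference}]
Let $\zeta=(\xi,\bar a(\xi))$ and let $S$ be a large integer. Independently of the medium, draw $z$ uniformly from the integer points with $z+Q_R^+\subset Q_S$. The medium shifted by $z$ has the same law as the original one, and $h:=f_\xi(z+\cdot)$ is a solution for it.

For a unit lattice cube $P\subset Q_R^+$, the cube $z+P$ is uniformly distributed over a family of disjoint cubes that fill a fraction $1-O(R/S)$ of $Q_S$. Since $w(f_\xi)$ and $[f_\xi]$ are nonnegative, as $S\to\infty$,
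\[
\E\avg{w(h)}_P\le(1+o(1))\E\avg{w(f_\xi)}_{Q_S},\qquad\E\avg{[h]}_P\le(1+o(1))\E\avg{[f_\xi]}_{Q_S}.
\]
H\"older's inequality on the uncovered part of $Q_S$ gives $\E\avg{h}_P=\E\avg{f_\xi}_{Q_S}+o(1)$. By Theorem \ref{thm:qual}, \eqref{eq:affine} and bounded convergence, $\E\avg{f_\xi}_{Q_S}\to\zeta$ and $\E\avg{[f_\xi]}_{Q_S}\to[\zeta]$.
\end{proof}

\section{Proof of Lemma \ref{lem:divcurl}}
\label{app:divcurl}

By scaling, let $R=1$. For $1<r<\infty$, $\psi\in L^{r'}$ and $v\in L^r$, expanding $\psi$ in martingale differences gives
\begin{equation}
\label{eq:telescope}
|\avg{\psi\cdot v}|\le\norm{\psi}_{r'}\norm{\Pi_0v}_r+\sum_{m\ge1}\norm{\psi-\Pi_{m-1}\psi}_{r'}\norm{\Pi_mv}_r.
\end{equation}
By Poincar\'e's inequality, $\norm{\psi-\Pi_m\psi}_{r'}\le C2^{-m}\norm{\nabla\psi}_{r'}$. This proves the second claim.

Every mean-zero $F\in L^{p'}(Q)$ is the divergence of a field $\Psi\in W_0^{1,p'}(Q;\R^d)$ with $\norm{\nabla\Psi}_{p'}\le C\norm{F}_{p'}$ \cite{Bog79}. Since $\avg{uF}=-\avg{\Psi\cdot\nabla u}$, duality and \eqref{eq:telescope} give $\norm{u-\Pi_0u}_p\le C\sum_{l\ge0}2^{-l}\norm{\Pi_l\nabla u}_p$. We apply this in each dyadic cube of generation $m$, and use Minkowski's inequality to get
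\[
\norm{u-\Pi_mu}_p\le C\sum_{l\ge m}2^{-l}\norm{\Pi_l\nabla u}_p\le C2^{-m/2}\wn{\nabla u}_p.
\]
The case $m=0$ is the first claim. It also follows that
\[
\norm{u\psi-\Pi_m(u\psi)}_p\le2\norm{u\psi-(\Pi_mu)(\Pi_m\psi)}_p\le C2^{-m/2}\wn{\nabla u}_p.
\]
The third claim is now \eqref{eq:telescope}, applied to $u\psi$ and $j$. \qed

\section{Proof of Lemma \ref{lem:decay}}
\label{app:decay}

The class \eqref{eq:class} is preserved by the rescaling $u\mapsto u(x_0+R\,\cdot)/R$, so we work on $B_1$. We may assume that $\rho\le1/4$. Write $h=(\nabla u,j)$ with $u$ of mean zero, and put $I:=\int_{B_1}w(h)\ge|B_1|$.

\textbf{Case 1: $p<d$.} We follow the constants in De Giorgi's iteration. Test the equation with $\eta^p(u-\lambda)_+$, where $\eta$ is a cutoff. Using \eqref{eq:basic}, $|j|\le K(1+|\nabla u|^{p-1})$ and Young's inequality, we get
\begin{equation}
\label{eq:cacc}
\int\eta^p|\nabla(u-\lambda)_+|^p\le K\int|\nabla\eta|^p(u-\lambda)_+^p+K\int_{\{u>\lambda\}}\eta^p.
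\end{equation}
For $H\ge1$, let $\lambda_i:=H(1-2^{-i})$, let $B^i$ be the ball of radius $(1+2^{-i})/2$, and let $y_i:=H^{-p}\int_{B^i}(u-\lambda_i)_+^p$. Then $|B^i\cap\{u>\lambda_{i+1}\}|\le2^{(i+1)p}y_i$. Apply the Sobolev inequality $\int|v|^p\le C|\{v\neq0\}|^{p/d}\int|\nabla v|^p$ to $v=\eta(u-\lambda_{i+1})_+$, with $\eta$ a cutoff between $B^{i+1}$ and $B^i$. Together with \eqref{eq:cacc}, it gives
\[
y_{i+1}\le K4^{pi}y_i^{1+p/d}.
\]
If $y_0\le K^{-d/p}4^{-d^2/p}$, induction shows that $y_i\le4^{-di}y_0$, so $u\le H$ on $B_{1/2}$. By Poincar\'e's inequality, this condition holds for some $H\le KI^{1/p}$. The same argument applies to $-u$. Finally, \eqref{eq:cacc} with $\lambda=-2H$ and a cutoff between $B_\rho$ and $B_{2\rho}$ gives
\[
\int_{B_\rho}w(h)\le K\rho^{d-p}H^p\le K\rho^{d-p}I.
\]

\textbf{Case 2: $p>d$.} Let $u_-$ and $u_+$ be the infimum and supremum of $u$ on $B_\rho$. Morrey's inequality gives $u_+-u_-\le C\rho^{1-d/p}I^{1/p}$. Let $v:=\min\{\max\{u,u_-\},u_+\}-u_-$, and let $\eta$ be a cutoff between $B_{1/2}$ and $B_1$. We have $j\cdot\nabla v\ge0$ almost everywhere, and $\nabla v=\nabla u$ on $B_\rho$. Therefore
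\[
\int_{B_\rho}[h]\le\int\eta\,j\cdot\nabla v=-\int v\,j\cdot\nabla\eta\le C(u_+-u_-)I^{1/p'}\le C\rho^{1-d/p}I.
\]
We conclude by \eqref{eq:basic}. \qed

\section{Missing proofs for Theorem \ref{thm:conformal}}
\label{app:conformal}

Note that $pp'=p+p'\ge4$. Hence $s\le1/4$, $\chi\ge4(p+p')$, and $s\hat p<1$, where $\hat p:=\max\{p,p'\}$. For a normalized weight, the definition of $\Theta$ shows that every gradient $e$ on a cube $Q$ satisfies
\begin{equation}
\label{eq:coarse}
\norm{\Pi_ie}_p\le C2^{si}\Theta(Q)\norm{Ae}_p,\qquad\text{and therefore}\qquad\wn{e}_p\le C\Theta(Q)\norm{Ae}_p.
\end{equation}
The same holds for divergence-free fields, with $(p',A^{-T})$ in place of $(p,A)$.

\subsection{Proof of Lemma \ref{lem:step}}

Write $Q^m:=Q_{2^m\rho}$. In this proof $C$ depends only on $(d,p)$, and $C_H$ may also depend on $H$.

\emph{Step 1: reduction to $\theta$.} If $V$ is partitioned, up to a null set, into countably many cells $V_i$, then H\"older's inequality gives
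\begin{equation}
\label{eq:thetasub}
\theta(V)^{\hat p}\le\sum_i\frac{|V_i|}{|V|}\theta(V_i)^{\hat p}.
\end{equation}
In particular, $\norm{\theta(Q^m)}_{L^\chi(\Prob)}\le H$ for all $m\ge0$.

Let $\theta_i$ be the maximum of $\theta$ over the dyadic subcubes of $Q^m$ of generation $i$. Take a cell $V\subset Q^m$, put $\varrho:=\varrho_{Q^m}(V)$, and partition $V$ into maximal dyadic cubes. Those of generation $i$ lie within $C2^{-i}$ side lengths of $Q^m$ from $\partial V$. Since $V$ is convex, they fill at most a fraction $C\min\{1,2^{-i}/\varrho\}$ of it. As $s\hat p<1$, \eqref{eq:thetasub} gives $\theta(V)\le C\varrho^{-s}\sup_i2^{-si}\theta_i$. Thus $\Theta(Q^m)\le C\sup_i2^{-si}\theta_i$.

For $i>m$, the quantity $2^{-si}\theta_i$ is at most $2^{-sm}$ times the maximum of $\Theta$ over the subcubes of side $\rho$. Taking a maximum of $2^{id}$ identically distributed variables multiplies the $L^\chi$ norm by at most $2^{id/\chi}=2^{si/2}$. Therefore
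\begin{equation}
\label{eq:recursion}
\norm{\Theta(Q^m)}_{L^\chi(\Prob)}\le C\sum_{i=0}^m2^{-si/2}\norm{\theta(Q^{m-i})}_{L^\chi(\Prob)}+C2^{-sm/2}H.
\end{equation}
In particular, the left side is at most $CH$ for all $m$. By \eqref{eq:recursion}, it now suffices to prove that $\norm{\theta(Q^m)}_{L^\chi(\Prob)}\le C$ for all $m\ge C_H$.

\emph{Step 2: a scale at which the maximizer is almost constant.} We adapt the comparison of maximizers from \cite{AS16}. Let $(\Phi,\Phi',r,\mathsf A)$ stand for either $(\mu,\nu,p,A)$ or $(\nu,\mu,p',A^{-T})$, and let $b$ be a unit vector. The maximizer $v$ for $\Phi(Q^m,b)$ is unique and satisfies $\norm{\mathsf Av}_r^r=b\cdot\avg{v}=r'\Phi(Q^m,b)$. Writing $\Theta=\Theta(Q^m)$, we get from \eqref{eq:coarse}
\[
0\le\Phi(Q^m,b)\le C\Theta^{r'},\qquad\norm{\Pi_iv}_r\le C2^{si}\Theta^{r'}.
\]
So the sequence $\E\Phi(Q^m,b)$ is nonincreasing with values in $[0,C_H]$. Given $l\in\mathbb N$, there is therefore $m\in\{l,2l,\dots,l^2\}$ with
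\[
\E\Phi(Q^{m-l},b)-\E\Phi(Q^m,b)\le C_H/l.
\]
Fix this $m$. Let $\tilde v$ be the field on $Q^m$ that equals, on each subcube of generation $l$, the maximizer for that subcube. We use the standard lower bound on the gap between the $r$-th power and its linearization, whose scalar form is the one used in \cite{AKPS19,EE23}:
\[
\tfrac1r|y|^r-\tfrac1r|z|^r-|z|^{r-2}z\cdot(y-z)\ge c(|y|+|z|)^{r-2}|y-z|^2.
\]
On each subcube, $v-\tilde v$ is an admissible variation, so the first-order term vanishes by optimality of $\tilde v$. It follows that $\E\avg{(|\mathsf Av|+|\mathsf A\tilde v|)^{r-2}|\mathsf A(v-\tilde v)|^2}\le C_H/l$. Using H\"older's inequality if $r<2$, we deduce that
\[
\E\norm{\mathsf A(v-\tilde v)}_r^r\le C_H\,l^{-\min\{1,r/2\}}.
\]
The definition of $\theta$ on each subcube and H\"older's inequality then give $\E\norm{\Pi_l(v-\tilde v)}_1\le C_Hl^{-c}$.

The averages of $\tilde v$ over the subcubes are identically distributed, with second moment at most $C_H$. Let $b'$ be their common mean. Sorted by the parity of their position, they form $2^d$ families of independent variables. Hence, for $i\le l$,
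\[
\E\norm{\Pi_iv-b'}_r\le C_H2^{id}\bigl(l^{-c}+2^{-(l-i)d/2}\bigr).
\]
The generations beyond $i$ contribute at most $C_H2^{-i/4}$ to $\E\wn{v-b'}_r$. Choosing first $i$ and then $l$, we can make $\E\wn{v-b'}_r\le\varepsilon$ for any given $\varepsilon>0$, with $l$ depending only on $(\varepsilon,H,d,p)$.

\emph{Step 3: a universal bound in expectation.} Let $v'$ be the maximizer for $\Phi'(Q^m,b')$. As above, $\norm{\Pi_iv'}_{r'}\le C_H2^{si}\Theta^r$. One of $v,v'$ is a gradient and the other is divergence-free. Young's inequality gives $\frac1r|\mathsf Av|^r+\frac1{r'}|\mathsf A^{-T}v'|^{r'}\ge\varphi_t\,v\cdot v'$, so
\[
\Phi(Q^m,b)+\Phi'(Q^m,b')-b\cdot b'\le b\cdot\avg{v-b'}+\avg{(1-\varphi_t)b'\cdot v'}-\avg{\varphi_t(v-b')\cdot v'}.
\]
The first term on the right has expectation at most $\varepsilon$. For the second, note that $\norm{1-\varphi_t}_r\le Ct^{1/r}$ and $\norm{\varphi_t-\Pi_i\varphi_t}_r\le Ct^{1/r}\min\{1,2^{-i}/t\}$. By \eqref{eq:telescope}, this term is at most $C_Ht^{1/r-s}\Theta^r$. By \eqref{eq:divcurl}, the expectation of the third is at most
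\[
Ct^{-2}\bigl(\E\wn{v-b'}_r\bigr)^{1/2}\bigl(\E\bigl[\wn{v-b'}_r\wn{v'}_{r'}^2\bigr]\bigr)^{1/2}\le C_Ht^{-2}\varepsilon^{1/2},
\]
because $r'+2r\le\chi$. Choose $t$ and then $\varepsilon$ so that the three expectations add up to at most $1$. By \eqref{eq:annealed} and normalization, $\E\Phi'(Q^m,b')\ge c|b'|^r$. Thus
\[
\E\Phi(Q^{l^2},b)\le\E\Phi(Q^m,b)\le1+|b'|-c|b'|^r\le C,
\]
and this bound no longer depends on $H$.

\emph{Step 4: higher moments.} For $m\ge l^2$, the variable $\Phi(Q^m,b)$ is at most an average of $2^{(m-l^2)d}$ translates of $\Phi(Q^{l^2},b)$. These again form $2^d$ families of independent variables, and their $L^{\chi/r'}$ norms are at most $C_H$. As $\chi/r'\ge2$, the Marcinkiewicz--Zygmund inequality gives
\[
\norm{\Phi(Q^m,b)}_{L^{\chi/r'}(\Prob)}\le C+C_H2^{-(m-l^2)d/2}.
\]
Finally, $\theta(V)\le C\sum_b\bigl(\nu(V,b)^{1/p}+\mu(V,b)^{1/p'}\bigr)$, where $b$ runs over the coordinate vectors. So $\norm{\theta(Q^m)}_{L^\chi(\Prob)}\le C$ for $m\ge C_H$, as required. \qed

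\subsection{Proof of Lemma \ref{lem:hole}}

We may assume that $\ell\ge K$, as otherwise there is nothing to prove. Let $M$ be given by Proposition \ref{prop:deform}, and pass to the variables $y=M^{-1}x$ and the weight $\tilde A(y)=\Lambda A(My)M^{-T}$. A solution becomes a pair $(e,j)=(\nabla u,j)$ with $e\cdot j\ge0$. By \eqref{eq:weight}, in which the two factors of $\Lambda$ from $\tilde A$ cancel on taking a product, it satisfies on every set $V$
\begin{equation}
\label{eq:product}
\norm{\tilde Ae}_{p,V}\norm{\tilde A^{-T}j}_{p',V}\le\Gamma\avg{e\cdot j+\Lambda}_V.
\end{equation}
Fix a block $P$. Let $y_0$ be an integer point nearest to the center of $M^{-1}P$, and define
\[
\mathcal I(\rho):=\int_{\{|y-y_0|_\infty<\rho\}}(e\cdot j+\Lambda).
\]
Choose a power of two $\rho_0\le K\ell$, above the threshold of Proposition \ref{prop:deform}, such that the domain of $\mathcal I(\rho_0)$ contains $M^{-1}P$. The domain of $\mathcal I(\rho)$ lies in $M^{-1}Q_R^+$ when $\rho\le R/K$. Since $\ell\ge K$, we can therefore use all the radii $\rho_0,4\rho_0,\dots,4^m\rho_0$ for some $m\ge\frac14\log_2\ell$.

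Let $\rho=4^i\rho_0$ with $i<m$, and let $V:=\{\rho<|y-y_0|_\infty<4\rho\}$. Cover the shell $\{2\rho\le|y-y_0|_\infty\le3\rho\}$ by the cubes of side $\rho$ centered at its points in $y_0+(\rho/2)\Z^d$. There are at most $C$ of them, and they are lattice cubes contained in $V$. Let $\Theta^{(i)}$ be the maximum of $\Theta$ over these cubes. Because $d\ge2$, any two are joined by a chain in which neighbors share half their volume. By Lemma \ref{lem:divcurl} and \eqref{eq:coarse}, the averages of $u$ over the cubes are thus all within $C\rho\,\Theta^{(i)}\norm{\tilde Ae}_{p,V}$ of a single number $u_0$.

Let $\eta$ be a cutoff that drops from $1$ to $0$ across the shell. Split $\nabla\eta$ by a partition of unity subordinate to the cubes. On each cube, write $u-u_0$ as a mean-zero function plus a constant, and apply the last two estimates of Lemma \ref{lem:divcurl}. With \eqref{eq:coarse} and \eqref{eq:product}, this gives
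\[
\int\eta\,e\cdot j=-\int(u-u_0)\nabla\eta\cdot j\le C\Gamma(\Theta^{(i)})^2\int_V(e\cdot j+\Lambda).
\]
Since also $\Lambda(2\rho)^d\le\int_V(e\cdot j+\Lambda)$, we get $\mathcal I(\rho)\le(1+C\Gamma(\Theta^{(i)})^2)(\mathcal I(4\rho)-\mathcal I(\rho))$, that is,
\[
\mathcal I(\rho)\le\Bigl(1-\frac1{2+C\Gamma(\Theta^{(i)})^2}\Bigr)\mathcal I(4\rho).
\]
The variables $\Theta^{(i)}$ depend on the weight in regions at distance at least $1$ from one another, so they are independent. By Proposition \ref{prop:deform}, there is $H=H(d,p)$ with $\Prob(\Theta^{(i)}>H)\le2^{-8d-10}$. The probability that at least $m/2$ of them exceed $H$ is then at most $2^m2^{-(4d+5)m}\le\ell^{-d-1}$.

Let $\mathcal G$ be the event that this happens for none of the $\ell^d$ blocks, so that $\Prob(\mathcal G^c)\le1/\ell$. On $\mathcal G$, for every block and every solution,
\[
\mathcal I(\rho_0)\le\Bigl(1-\frac1{2+C\Gamma H^2}\Bigr)^{m/2}\mathcal I(4^m\rho_0)\le\ell^{-\beta}\mathcal I(4^m\rho_0).
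\]
The product $e\cdot j$ is unaffected by the change of variables, and by \eqref{eq:basic}, $[h]+\Lambda$ and $w(h)$ agree up to a factor $K$. This proves \eqref{eq:spread}. \qed

\section{Proof of Proposition \ref{prop:convert}}
\label{app:convert}

It suffices to treat $\rho\in[R,2R]$, and then take a union bound over $R,2R,4R,\dots$. We may assume that $R\ge K$, because the energy estimate bounds the left side of \eqref{eq:main} by $K$. We may also assume that $\alpha_0\le1/d$.

\emph{Step 1: tails of the defect.} Fix $\sigma'\in(\sigma,d)$ and a lattice cube $Q$ of side $\ell$. Let $S$ be the largest power of four with $S^{d+1}\le\ell^{d-\sigma'}$. The cubes $z+Q_S\subset Q$ with $z\in(S+1)\Z^d$ have independent defects. They fill all of $Q$ except a fraction $C(1/S+S/\ell)\le CS^{-\alpha_0}$. By \eqref{eq:subadd}, Proposition \ref{prop:defect} and Hoeffding's inequality, for every $\zeta\in\G$,
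\[
\Prob\bigl(J(Q,\zeta)>Kw(\zeta)S^{-\alpha_0}\bigr)\le\exp\bigl(-(\ell/S)^dS^{-2\alpha_0}\bigr)\le\exp(-\ell^{\sigma'}).
\]

\emph{Step 2: a uniform bound.} Take $\ell:=\lfloor R^{1-\vartheta}\rfloor$, with $\vartheta\in(0,1/2)$ so small that $(1-\vartheta)\sigma'>\sigma$ and $S^{-\alpha_0}\le CR^{-\vartheta}$. Fix $L_1\ge1$, to be chosen in Step 4, and put $D:=L_1^p$ and $D':=DR^{d+1}$. On the set $\{w\le D'\}$, both $J(Q,\cdot)$ and $w$ vary by at most
\[
K\bigl(D'^{1/p'}|\xi-\xi'|+D'^{1/p}|q-q'|\bigr)
\]
between $(\xi,q)$ and $(\xi',q')$. Indeed, only solutions with $\avg{w(f)}\le KD'$ matter. So a net of $CR^C$ points in $\G\cap\{w\le D'\}$ determines both functions there up to $KD/R$. Every cube of side $\ell+1$ contains a lattice cube of side $\ell$. By a union bound and \eqref{eq:subadd}, with probability at least $1-C\exp(-R^\sigma)$,
\begin{equation}
\label{eq:uniform}
J(Q,\zeta)\le KR^{-\vartheta}(w(\zeta)+D)
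\end{equation}
for all cubes $Q\subset B_{2R}$ of side $\ell+1$ and all $\zeta\in\G$ with $w(\zeta)\le D'$. We work on this event from now on.

\emph{Step 3: the case where $\bar u$ is $L_1$-Lipschitz.} Rescale $B_\rho$ to $B_1$, and subtract a constant so that $\bar u(0)=0$. Put $\delta:=(\ell+1)/\rho$, which is comparable to $R^{-\vartheta}$, and $t:=\delta^{1/3}$. Let $f=(e,j)$ and $\bar f=(\bar e,\bar\jmath)$ be the pairs of $u$ and $\bar u$. Then $w(\bar f)\le KD$ pointwise and $\int w(f)\le KD$.

Write $v^\delta(x)$ for the average of $v$ over the cube of side $\delta$ centered at $x$. Let $\psi$ be a cutoff between $B_{1-2t}$ and $B_{1-t}$. Near its support, $f^\delta$ is a pair. For $u_1\in\{u,u^\delta,\bar u\}$ and $j_1\in\{j,j^\delta,\bar\jmath\}$, integration by parts gives
\begin{align*}
\Bigl|\int\psi(e^\delta-e)\cdot j_1\Bigr|&=\Bigl|\int(u^\delta-u)\nabla\psi\cdot j_1\Bigr|\le KD\delta/t,\\
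\Bigl|\int\psi\nabla u_1\cdot(j^\delta-j)\Bigr|&=\Bigl|\int\bigl((u_1\nabla\psi)^\delta-u_1\nabla\psi\bigr)\cdot j\Bigr|\le KD\delta/t^2.
\end{align*}
Also $|\int\psi([f]^\delta-[f])|=|\int(\psi^\delta-\psi)[f]|\le KD\delta/t$. Since $u-\bar u$ vanishes on the boundary, $\int_{B_1}[f-\bar f]=0$. Hence, by \eqref{eq:basic},
\[
\int\psi[f-\bar f]=-\int_{B_1}(1-\psi)[f-\bar f]\le KDt.
\]
Setting $\Delta:=[f]^\delta-[f^\delta]$, we conclude that
\begin{equation}
\label{eq:small}
\int\psi\Delta\le KDt,\qquad\int\psi[f^\delta-\bar f]\le KDt.
\end{equation}

Let $x\in\operatorname{supp}\psi$, and let $\zeta\in\G$ satisfy $w(\zeta)\le K(D+w(f)^\delta(x))$. This bound is at most $KD\delta^{-d}\le D'$, so \eqref{eq:uniform} applies. At the point $x$, it says that
\begin{equation}
\label{eq:minty}
\Delta+[f^\delta-\zeta]\ge-K\delta\bigl(D+w(f)^\delta\bigr).
\end{equation}
We use two such choices of $\zeta=(\xi,\bar a(\xi))$. First let $\xi=(e^\delta+\bar e)/2$. Then $[f^\delta-\bar f]=2[f^\delta-\zeta]+2[\zeta-\bar f]$, so \eqref{eq:small} and \eqref{eq:minty} give $\int\psi[\zeta-\bar f]\le KDt$. By Lemma \ref{lem:abar} and \eqref{eq:holder},
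\begin{equation}
\label{eq:grad}
\int\psi|e^\delta-\bar e|^p\le KDt^{p/\gamma}.
\end{equation}
Next let $\xi=e^\delta+t^{1/2}y$, where $y:=|j^\delta-\bar\jmath|^{p'-2}(j^\delta-\bar\jmath)$. Then $[f^\delta-\zeta]=-t^{1/2}y\cdot(j^\delta-\bar a(\xi))$. Using \eqref{eq:small} and \eqref{eq:minty}, and then Lemma \ref{lem:abar}, \eqref{eq:holder} and \eqref{eq:grad}, we obtain
\begin{equation}
\label{eq:flux}
\int\psi|j^\delta-\bar\jmath|^{p'}\le KDt^{1/2}+\int\psi\,y\cdot(\bar a(\xi)-\bar a(\bar e))\le KDt^{\kappa/\gamma^2}.
\end{equation}

Let $\norm{F}_{p'}\le1$. By the Calder\'on--Zygmund estimate, $F=\dv\Psi$ for some $\Psi$ with $W^{1,p'}(B_1)$ norm at most $C$. Then
\[
-\int(u-\bar u)F=\int(1-\psi)\Psi\cdot(e-\bar e)+\int\bigl(\psi\Psi-(\psi\Psi)^\delta\bigr)\cdot e+\int\psi\Psi\cdot(e^\delta-\bar e).
\]
The first term is at most $KL_1t^{1/p'}$ in absolute value, by the trace inequality for $\Psi$ on spheres. The second is at most $KL_1\delta/t$, and the third is controlled by \eqref{eq:grad}. Thus $\norm{u-\bar u}_p\le KL_1R^{-c_1}$ for a constant $c_1>0$ that does not depend on $L_1$ or $\Lambda$. For a field with $|\Psi|+|\nabla\Psi|\le1$, the same splitting and \eqref{eq:flux} give $|\int\Psi\cdot(j-\bar\jmath)|\le KL_1^{p-1}R^{-c_1}$, after decreasing $c_1$.

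\emph{Step 4: general boundary values.} We stay on $B_1$. Let $g_\lambda$ be the mollification of $g$ at scale $\lambda:=R^{-c_1/(2p)}$. Then $|g-g_\lambda|\le L\lambda$, $|\nabla g_\lambda|\le L$ and $|\nabla^2g_\lambda|\le CL/\lambda$. Let $u_\lambda$ and $\bar u_\lambda$ be the corresponding solutions.

The barrier argument of \cite{HS66} shows that $\bar u_\lambda$ is $CL/\lambda$-Lipschitz, whatever the contrast. Indeed, $|x-x_0|^2=2(1-x\cdot x_0)$ on the unit sphere. So at every boundary point $x_0$, the boundary values are touched from above and below by affine functions of slope at most $CL/\lambda$. Affine functions solve the homogenized equation, and the comparison principle gives $|\bar u_\lambda-g_\lambda|\le CL(1-|x|)/\lambda$. Comparing $\bar u_\lambda$ with $\bar u_\lambda(\cdot+z)+CL|z|/\lambda$ on $B_1\cap(B_1-z)$ proves the Lipschitz bound.

We may therefore take $L_1:=CL/\lambda$ in Steps 2 and 3. For the data $g_\lambda$, this bounds the left side of \eqref{eq:main} by $K\lambda^{-p}R^{-c_1}=KR^{-c_1/2}$.

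It remains to compare $g$ with $g_\lambda$. Multiplying $g-g_\lambda$ by a cutoff supported within distance $\lambda$ of the sphere gives a function $\tilde g$ with the same trace, with $|\tilde g|\le L\lambda$ and $\norm{\nabla\tilde g}_p\le CL\lambda^{1/p}$. If $f_\lambda=(e_\lambda,j_\lambda)$ is the pair of $u_\lambda$, then
\[
\int[f-f_\lambda]=\int\nabla\tilde g\cdot(j-j_\lambda)\le KL^p\lambda^{1/p}.
\]
By \eqref{eq:class}, \eqref{eq:holder} and Poincar\'e's inequality, $\norm{u-u_\lambda}_p\le KL\lambda^c$ and $\norm{j-j_\lambda}_{p'}\le KL^{p-1}\lambda^c$. By Lemma \ref{lem:abar}, the same bounds hold for the homogenized solutions. The triangle inequality gives \eqref{eq:main}. \qed

\end{document}
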